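\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\subjclass[2020]{Primary: 47B36, 37B10. Secondary: 37D25, 37E05}
\keywords{Schr\"odinger operator, subshift, chain of substitutions, complexity,
zero measure spectrum, Hausdorff dimension}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\renewenvironment{proof}{\noindent {\bf Proof.}}{ \hfill\qed\\ }
\newenvironment{proofof}[1]{\noindent {\bf Proof of #1.}}{ \hfill\qed\\ }

\def\A{\mathcal{A}}
\def\Om{\Omega}
\def\om{\omega}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Zero measure spectrum for subshifts of low complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

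\begin{abstract}
We study Schr\"odinger operators whose potentials run over a subshift
without periodic points. We show that the spectrum has Lebesgue measure zero
if the complexity is linear, and that this can fail under any superlinear
bound. If there are only countably many ergodic measures, the spectrum has
measure zero as soon as $\sum n^{-2}\log p(n)<\infty$. This covers every
minimal interval exchange, and polyhedral codings of every minimal torus
translation and skew shift.
\end{abstract}
\maketitle

\section{Introduction}
Discrete Schr\"odinger operators with a finite-valued, ordered but
non-periodic potential have long served as models of one-dimensional
quasicrystals, see e.g.\ the survey \cite{D}. In the classical examples the
spectrum is a Cantor set of Lebesgue measure zero. This was proved for the
Fibonacci potential in \cite{Su}, for Sturmian potentials in \cite{BIST}, and
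for linearly recurrent subshifts in \cite{L}. Simon \cite{Si} conjectured
the same for every minimal aperiodic subshift, but Avila, Damanik and Zhang
\cite{ADZ} found a counterexample. The problem that remains is to decide how
much order is enough.

The main positive result is due to Damanik and Lenz \cite{DL1}: the spectrum
has measure zero under Boshernitzan's condition (B). This condition holds for
almost every coding of a rotation by intervals, almost every interval exchange
and almost every Arnoux--Rauzy subshift. In each of these families it also has
exceptions \cite{DL2}, and it always fails in the absence of unique ergodicity.
Some subshifts without (B), such as simple Toeplitz subshifts, are treated in
\cite{LQ,GLNS}. For several frequencies, Chaika, Damanik, Fillman and Gohlke
\cite{CDFG} verified (B) for specially constructed codings of almost every
translation of $\T^2$. As far as we know, the problem was open for general
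subshifts of linear complexity, for the exceptional members of the three
families above, and for codings of $\T^d$, $d\geq2$, by arbitrary boxes. We
settle all these cases.

Our approach has parallels with the work of Bruin and Troubetzkoy \cite{BT} on
interval translation maps, whose terminology we borrow. By inducing repeatedly, they describe each map by a chain of
substitutions on three letters. A parameter is of finite type if the induction
reaches a region where the dynamics is trivial, and the parameters of infinite
type form a null set. They also study the products of matrices along the chain
by means of invariant cones. Here we take the energy as the parameter, and let
the chain of substitutions act on the transfer matrices. We call an energy of
finite type if, at some level, the induced matrices admit expanding invariant
cones. The spectrum consists of energies of infinite type, and we show that
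these form a null set.

In \cite{BT} the measure estimate comes from the expansion of the
renormalization map. We have no such expansion. We use instead an identity of
Boole \cite{Bo}, which bounds the set of energies at which two transfer
matrices cancel, uniformly in the words that they represent. Unlike
\cite{DL1}, we do not prove uniform convergence at every energy, only outside a
negligible set.

\section{Statement of results}
Let $\A\subset\R$ be finite, let $S$ be the shift on $\A^{\Z}$, and let
$\Om\subset\A^{\Z}$ be a subshift. A word is {\em legal} if it occurs in some
$\om\in\Om$. The {\em complexity} $p(n)$ is the number of legal words of
length $n$. For $\om\in\Om$ define $H_\om$ on $\ell^2(\Z)$ by
\[
(H_\om\psi)(i)=\psi(i+1)+\psi(i-1)+\om_i\psi(i),
\]
and let $\Sigma=\bigcup_{\om\in\Om}\sigma(H_\om)$. This set lies in
$I=[\min\A-2,\max\A+2]$. If $\Om$ is minimal, then $\sigma(H_\om)=\Sigma$ for
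all $\om$ and $\Sigma$ has no isolated points, see \cite{D}. In that case
$\Leb(\Sigma)=0$ implies that $\Sigma$ is a Cantor set.

The transfer matrix of a word $w=w_1\dots w_n$ at energy $E$ is
\[
A_w=A_w(E)=\begin{pmatrix}E-w_n&-1\\1&0\end{pmatrix}\cdots
\begin{pmatrix}E-w_1&-1\\1&0\end{pmatrix},
\]
so that $A_{uv}=A_vA_u$. Write $A^n(\om)=A_{\om_0\dots\om_{n-1}}$. An invariant
probability measure $\nu$ has the Lyapunov exponent
\[
L_\nu(E)=\lim_n\frac1n\int\log\|A^n\|\,d\nu=\inf_n\frac1n\int\log\|A^n\|\,d\nu .
\]
Put $Z=\{E: L_\nu(E)=0\text{ for some ergodic }\nu\}$. We use two known
theorems.

\begin{itemize}
\item[(J)] (Johnson \cite{J}; see \cite{Zh} for this form.) If there are $c>0$
and $\kappa>1$ with $\|A^n(\om)\|\geq c\kappa^n$ for all $\om\in\Om$ and
$n\geq1$, then $E\notin\Sigma$.
\item[(K)] (Kotani \cite{K}.) If $\nu$ is ergodic and is not carried by a
periodic orbit, then $L_\nu(E)>0$ for Lebesgue almost every $E$.
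\end{itemize}

Our first result says that for a large class of zero entropy subshifts, very
little of the spectrum lies outside $Z$.

\begin{theorem}\label{thmHD}
Assume that
\begin{equation}\label{sum}
\sum_{n\geq1}\frac{\log p(n)}{n^2}<\infty .
\end{equation}
Then $\Sigma\setminus Z$ has Hausdorff dimension $0$.
\end{theorem}

Condition \eqref{sum} holds for polynomial complexity, and even for
$p(n)\leq\exp(n/\log^{1+\eps}n)$. We do not know whether zero entropy alone
would suffice. If there are no periodic points and countably many ergodic
measures, then $Z$ is a countable union of null sets by (K). Hence we obtain:

\begin{theorem}\label{thmMeas}
If $\Om$ has no periodic points, has at most countably many ergodic measures,
and satisfies \eqref{sum}, then $\Leb(\Sigma)=0$.
\end{theorem}

A finite set $W$ of legal words, each of length at least $2$, {\em tiles} $\Om$
if every $\om\in\Om$ is a concatenation of words from $W$. Such sets arise from
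inducing: the words are the itineraries of the branches of a first return map.
We say that $\Om$ has {\em finite rank} if there is $d$ such that, for every
$m$, some set of at most $d$ words of length at least $m$ tiles $\Om$. This is
the case if $\Om$ is generated by a chain of substitutions
$\chi_0\circ\chi_1\circ\cdots$ on $d$ letters for which the lengths of all the
words $\chi_0\circ\dots\circ\chi_n(a)$ tend to infinity. For example, the
subshifts of \cite{BT} have this property with $d=3$, and some of them are not
uniquely ergodic.

\begin{theorem}\label{thmRank}
If $\Om$ has finite rank and no periodic points, then $\Leb(\Sigma)=0$.
\end{theorem}

\begin{corollary}\label{corLin}
If $\Om$ has no periodic points and $\liminf p(n)/n<\infty$, then
$\Leb(\Sigma)=0$.
\end{corollary}

In particular every Arnoux--Rauzy subshift has zero measure spectrum. The bound
in Corollary~\ref{corLin} cannot be relaxed at all.

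\begin{theorem}\label{thmSharp}
Let $\#\A\geq2$ and $\varphi(n)\to\infty$. There is a minimal subshift
$\Om\subset\A^\Z$ without periodic points such that $p(n)\leq n\varphi(n)$ for
all large $n$ and $\Leb(\Sigma)>0$.
\end{theorem}

Thus an eventual bound $p(n)\leq P(n)$ forces zero measure spectrum for minimal
aperiodic subshifts if and only if $\liminf P(n)/n<\infty$. Taking
$\varphi(n)=\log n$, we also see that the assumption on the ergodic measures in
Theorem~\ref{thmMeas} cannot be dropped.

We give two applications. For an invertible map $T$ and a function $f$, let
$V_x$ be the potential $V_x(i)=f(T^ix)$.

\begin{corollary}\label{corIET}
Let $T$ be a minimal interval exchange transformation, for instance an
irrational rotation, and let $f$ be a step function, both continuous from the
right. If $V_x$ is not periodic, then $\sigma(H_{V_x})$ is a Cantor set of
measure zero.
\end{corollary}

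\begin{proof}
Let $\Om$ be the closure of the set of all the potentials $V_y$. The word
$V_y(0)\dots V_y(n-1)$ is constant on the atoms of a partition into $O(n)$
half-open intervals, so $p(n)=O(n)$. Every orbit visits each interval with
bounded gaps, so $\Om$ is minimal. As $V_x$ is not periodic, $\Om$ has no
periodic points, and Corollary~\ref{corLin} applies.
\end{proof}

Call $f:\T^d\to\R$ {\em polyhedral} if it takes finitely many values, and each
level set in $[0,1)^d$ is a finite union of sets defined by finitely many
strict or non-strict linear inequalities.

\begin{corollary}\label{corTorus}
Let $T$ be a minimal translation of $\T^d$, or a skew shift
$T(x)=(x_1+\alpha,x_2+x_1,\dots,x_d+x_{d-1})$ with $\alpha$ irrational. If $f$
is polyhedral and not almost everywhere constant, then $\sigma(H_{V_x})$ has
measure zero for every $x$.
\end{corollary}

\begin{proof}
Define $\Om$ as before. The map $T^k$ is affine, and the entries of its linear
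part grow at most polynomially in $k$. So the word $V_y(0)\dots V_y(n-1)$ is
determined by the position of $y\in[0,1)^d$ relative to polynomially many
hyperplanes, and $p(n)$ is polynomially bounded. The map $T$ is uniquely
ergodic, and the set of $y$ with a given initial word has a boundary of measure
zero. Therefore the frequency of each word converges uniformly, and the image
of Haar measure is the only invariant measure on $\Om$. If $\Om$ had a point of
period $q$, then this measure would be carried by its orbit, and
$f\circ T^q=f$ almost everywhere. This is impossible since $T^q$ is ergodic.
Now apply Theorem~\ref{thmMeas}.
\end{proof}

\section{Finite type implies no spectrum}
From now on $E\in I$. Let $M$ be the maximum of $\log\|A_a(E)\|$ over $a\in\A$
and $E\in I$. Since $\|A^{-1}\|=\|A\|$ in $SL(2,\R)$, adding or removing a
letter at either end of $w$ changes $\log\|A_w\|$ by at most $M$. We measure
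the cancellation between two words by the {\em defect}
\[
D(u,v)=\log\|A_u\|+\log\|A_v\|-\log\|A_{uv}\|\geq0 .
\]
An energy $E$ is of {\em finite type} if there are a set $W$ which tiles $\Om$
and a number $t\geq1$ such that
\begin{equation}\label{ft}
\begin{aligned}
\|A_w\|&\geq8t &&\text{for all } w\in W,\\
D(u,v)&\leq\log t &&\text{for all } u,v\in W \text{ with $uv$ legal.}
\end{aligned}
\end{equation}
The next statement is a form of the avalanche principle of Goldstein and Schlag
\cite{GS}. We include a proof by cones.

\begin{proposition}\label{propCone}
If $E$ is of finite type, then $E\notin\Sigma$.
\end{proposition}

\begin{proof}
Put $\eps=1/(64t^2)$. For $w\in W$, the singular value decomposition gives
\[
A_w=\|A_w\|\,(a_wb_w^{\top}+R_w),
\]
where $a_w$ and $b_w$ are unit vectors, the image of $R_w$ is orthogonal to
$a_w$, and $\|R_w\|=\|A_w\|^{-2}\leq\eps$. Let $u,v\in W$ with $uv$ legal. By
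\eqref{ft} we have $1/t\leq|\langle b_v,a_u\rangle|+3\eps$, hence
$|\langle b_v,a_u\rangle|\geq1/(2t)$.

Define the cones $C_w=\{x:|\langle b_w,x\rangle|\geq|x|/(4t)\}$. Take a unit
vector $x\in C_u$, and write $s=|\langle b_u,x\rangle|$ and $y=A_ux/\|A_u\|$.
Then $s\leq|y|\leq s+\eps$. Since $s/(4t)\geq4\eps$,
\[
|\langle b_v,y\rangle|\geq\frac{s}{2t}-\eps\geq\frac{s+\eps}{4t}
\geq\frac{|y|}{4t}.
\]
Thus $A_ux\in C_v$ and $|A_ux|\geq8ts\geq2$. It follows that a legal
concatenation of $j$ words from $W$ has a transfer matrix of norm at least
$2^j$.

Let $b$ be the largest length in $W$. After removing fewer than $2b$ letters
from its ends, a legal word of length $n>2b$ becomes a concatenation of at
least $n/b-2$ words from $W$. So $\|A^n(\om)\|\geq e^{-2bM}2^{n/b-2}$ for all
$\om$, and (J) applies.
\end{proof}

\section{Properties of the defect}
In this section we show that a large defect is rare in the energy. It is
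essential that the measure bound does not depend on the words.

\begin{lemma}\label{lemDefect}
Let $u,v$ be words of length at least $2$, and let $t\geq8$. The set
$B(u,v,t)=\{E\in I: D(u,v)>\log t\}$
\begin{itemize}
\item[(a)] is covered by at most $4|uv|$ intervals of length $16/t$;
\item[(b)] has Lebesgue measure at most $256/t$.
\end{itemize}
Consequently $\int_I D(u,v)\,dE\leq C_0:=\Leb(I)\log8+32$.
\end{lemma}

\begin{proof}
For a word $w$, let $H_w$ be the $|w|\times|w|$ matrix with $w$ on the
diagonal, ones next to the diagonal and zeros elsewhere. Let
$P(w)=\det(E-H_w)$, with $P=1$ for the empty word. By induction, for $n\geq2$,
\[
A_{w_1\dots w_n}=\begin{pmatrix}
P(w_1\dots w_n)&-P(w_2\dots w_n)\\
P(w_1\dots w_{n-1})&-P(w_2\dots w_{n-1})\end{pmatrix}.
\]
Let $x$ be either $u$, or $u$ without its first letter. Let $y$ be either $v$,
or $v$ without its last letter. Write $x'$ for $x$ without its last letter, and
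$y'$ for $y$ without its first letter. Up to sign, the entries of $A_u$ are the
numbers $P(x),P(x')$, those of $A_v$ are $P(y),P(y')$, and those of $A_{uv}$
are $P(xy)$.

Let $\Lambda$ be the set of eigenvalues of the four matrices $H_{xy}$, so
$\#\Lambda\leq4|uv|$. For $E\notin\Lambda$ put $G=(E-H_{xy})^{-1}$ and $i=|x|$.
Cramer's rule gives
\[
G_{i,i}=\frac{P(x')P(y)}{P(xy)},\quad
G_{i+1,i+1}=\frac{P(x)P(y')}{P(xy)},\quad
G_{i,i+1}=\frac{P(x')P(y')}{P(xy)}.
\]
Moreover $P(x)P(y)=P(xy)+P(x')P(y')$. Let $g(E)$ be the largest modulus of
these three entries of $G$, over the four choices of $(x,y)$. Then the product
of any entry of $A_u$ with any entry of $A_v$ is at most $(1+g)\|A_{uv}\|$ in
modulus. Hence
\[
\|A_u\|\,\|A_v\|\leq4(1+g)\|A_{uv}\|,
\]
and $g>t/4-1\geq t/8$ on $B(u,v,t)\setminus\Lambda$. Since
$g(E)\leq1/\dist(E,\Lambda)$, this proves (a).

For a unit vector $\phi$, the function $F(E)=\langle\phi,G\phi\rangle$ has the
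form $\sum_kc_k/(E-E_k)$, with distinct $E_k$, $c_k>0$ and $\sum c_k=1$.
Boole's identity states that
\[
\Leb\{|F|>\tau\}=2/\tau\qquad(\tau>0).
\]
Indeed, $\{F>\tau\}$ is a union of intervals $(E_k,E_k')$, where the $E_k'$ are
the roots of $F=\tau$, and Vi\`ete's formula gives
$\sum E_k'-\sum E_k=1/\tau$. The set $\{F<-\tau\}$ is treated in the same way.
By polarization, the three entries of $G$ above are bounded by the largest of
the values $|F|$ for $\phi=e_i$, $e_{i+1}$ and $(e_i\pm e_{i+1})/\sqrt2$. There
are $16$ functions $F$ in all, so $\Leb\{g>t/8\}\leq16\cdot16/t$. This proves
(b).

Finally, $\int_ID\,dE\leq\Leb(I)\log8+\int_{\log8}^\infty256e^{-s}ds=C_0$.
\end{proof}

\section{Dimension results}
Here we use the chain whose $j$-th level is the set $W_j$ of all legal words of
length $2^j$, $j\geq1$. Each word of $W_{j+1}$ is a concatenation of two words
of $W_j$, and each $W_j$ tiles $\Om$. Playing the number of words against small
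sets of energies also occurs in \cite{ADZ}, in a proof that certain densities
of states are singular.

\medskip

\begin{proofof}{Theorem~\ref{thmHD}}
Let $N_j=2^{j+3}p(2^{j+1})$. As $p$ is non-decreasing, \eqref{sum} implies
$\sum2^{-j}\log N_j<\infty$. Choose $K_j\geq1$ tending to infinity so slowly
that, with
\[
t_j=N_j^{K_j}\quad\text{and}\quad\eps_j=2^{-j-1}\log t_j,
\]
we still have $\sum\eps_j<\infty$. Let $B_j$ be the union of the sets
$B(u,v,t_j)$ over $u,v\in W_j$ with $uv$ legal. By Lemma~\ref{lemDefect}(a),
$B_j$ is covered by $N_j$ intervals of length $16/t_j$. For each $s>0$ the
series $\sum N_jt_j^{-s}=\sum N_j^{1-sK_j}$ converges, because $N_j\geq2^j$. So
$B=\limsup B_j$ has Hausdorff dimension $0$.

Fix $E\in I\setminus(B\cup Z)$. By Proposition~\ref{propCone} it is enough to
show that $E$ is of finite type. Take $j_0$ with $E\notin B_j$ for $j\geq j_0$.
The continuous functions $\lambda_j(\om)=2^{-j}\log\|A^{2^j}(\om)\|$ then
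satisfy
\begin{equation}\label{step}
0\leq\tfrac12\big(\lambda_j+\lambda_j\circ S^{2^j}\big)-\lambda_{j+1}\leq\eps_j
\qquad(j\geq j_0).
\end{equation}

\medskip

{\bf Claim 1:} The infimum $L$ of $L_\nu(E)$ over all invariant probability
measures $\nu$ is positive.

Integrating \eqref{step}, we see that $\int\lambda_j\,d\nu$ converges to
$L_\nu(E)$ uniformly in $\nu$. So $\nu\mapsto L_\nu(E)$ is continuous in the
weak$^*$ topology, and the infimum is attained. If it were $0$, then almost
every ergodic component of a minimizing measure would have exponent $0$. This
contradicts $E\notin Z$.

\medskip

{\bf Claim 2:} For all large $J$ we have $\lambda_J\geq L/2$ on $\Om$.

Fix $j\geq j_0$ with $\sum_{i\geq j}\eps_i\leq L/4$. For $J>j$, iterating
\eqref{step} gives
\[
\lambda_J\geq2^{j-J}\sum_{k=0}^{2^{J-j}-1}\lambda_j\circ S^{k2^j}-\frac L4 .
\]
Evaluate this at the points $S^r\om$, $0\leq r<2^j$, and take the average.
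Since $|\lambda_J(S^r\om)-\lambda_J(\om)|\leq2M2^{j-J}$, we get
\[
\lambda_J(\om)\geq2^{-J}\sum_{k=0}^{2^J-1}\lambda_j(S^k\om)-\frac L4-2M2^{j-J}.
\]
Every invariant probability measure has $\int\lambda_j\,d\nu\geq L$, and every
limit of empirical measures along longer and longer orbit segments is
invariant. So the Birkhoff average on the right is at least $L-o(1)$ as
$J\to\infty$, uniformly in $\om$. This proves the claim.

\medskip

For large $J$ and every $w\in W_J$ we now have
\[
\|A_w\|\geq\exp(2^{J-1}L)\geq8\exp(2^{J+1}\eps_J)=8t_J,
\]
because $\eps_J\to0$. Since also $E\notin B_J$, condition \eqref{ft} holds with
$W=W_J$ and $t=t_J$.
\end{proofof}

\section{Subshifts of finite rank}
In finite rank the words of one level may have very different lengths, and we
have no control of the intermediate scales. We therefore work at a single
level, using the following lemma.

\begin{lemma}\label{lemLong}
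Assume that $\Om$ has no periodic points. Let $K\geq1$, and let $w_k$ be legal
words with $|w_k|\to\infty$. Then the measure of
$F_k=\{E\in I:\|A_{w_k}\|\leq K\}$ tends to $0$.
\end{lemma}

\begin{proof}
Suppose, after passing to a subsequence, that $\Leb(F_k)\geq c>0$. Let
$n_k=|w_k|$, and choose $\om^k\in\Om$ with $\om^k_0\dots\om^k_{n_k-1}=w_k$. We
may assume that the measures $\frac1{n_k}\sum_{i<n_k}\delta_{S^i\om^k}$
converge to an invariant measure $\nu$. No ergodic component of $\nu$ is
periodic, and $L_\nu$ is the average of the exponents of these components. By
(K) and Fubini's theorem, $L_\nu>0$ almost everywhere. So there is $\eta>0$
with
\begin{equation}\label{eta}
\int_{F_k}L_\nu\,dE\geq\eta\qquad\text{for all }k.
\end{equation}

Fix $m\geq2$ and let $q=\lfloor n_k/m\rfloor$. For $0\leq r<m$, cut the word
$z=\om^k_r\dots\om^k_{r+qm-1}$ into blocks $y_1,\dots,y_q$ of length $m$. Then
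\[
\sum_{i=1}^q\log\|A_{y_i}\|=\log\|A_z\|+\sum_{i=1}^{q-1}D(y_1\dots y_i,y_{i+1}).
\]
The word $z$ is obtained from $w_k$ by adding or removing at most $2m$ letters
at the ends, so $\log\|A_z\|\leq\log K+2mM$ on $F_k$. Integrate over $F_k$
using Lemma~\ref{lemDefect}, sum over $r$, and divide by $qm^2$. This gives
\[
\int_{F_k}\frac1{qm}\sum_{i=0}^{qm-1}\frac{\log\|A^m(S^i\om^k)\|}{m}\,dE
\leq\frac{C_0}m+\frac{\Leb(I)(\log K+2mM)}{qm}.
\]
The matrix $A^m(\om)$ depends on only $m$ letters of $\om$. So, as
$k\to\infty$, the integrand on the left converges uniformly on $I$ to
$\frac1m\int\log\|A^m\|\,d\nu\geq L_\nu$. With \eqref{eta} we obtain
$\eta\leq C_0/m$. This is false for large $m$.
\end{proof}

\begin{proofof}{Theorem~\ref{thmRank}}
Let $d$ be as in the definition of finite rank, and fix $t\geq8$. By
Lemma~\ref{lemLong}, $\Om$ is tiled by a set $W$ of at most $d$ words which are
so long that
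\[
\Leb\{E\in I:\|A_w\|<8t\}\leq1/t\qquad(w\in W).
\]
By Lemma~\ref{lemDefect}(b), condition \eqref{ft} then holds on $I$ outside a
set of measure at most $(d+256d^2)/t$. This set contains $\Sigma$ by
Proposition~\ref{propCone}. Let $t\to\infty$.
\end{proofof}

\begin{proofof}{Corollary~\ref{corLin}}
We check that $\Om$ has finite rank. For minimal subshifts this is known, see
\cite{F,DDMP}; the argument is short, so we give it.

There is an integer $C\geq1$ such that $p(n+1)-p(n)\leq C$ for infinitely many
$n$. Fix such an $n$. Call a legal word of length $n$ {\em special} if it has
more than one legal extension by a letter on the right. There are at most $C$
special words, and they have at most $2C$ such extensions in total. Call $i$ a
{\em marker} of $\om$ if $\om_{i-n}\dots\om_{i-1}$ is special.

From a marker and the letter at it, the sequence is determined up to the next
marker. Among any $p(n)+1$ consecutive positions there is a marker. Otherwise a
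word would repeat with a forced continuation, $\om$ would be eventually
periodic, and $\Om$ would contain a periodic point. So the markers cut every
$\om$ into finite pieces, and at most $2C$ different pieces occur in all of
$\Om$. Cutting only at every $C$-th marker, we write each $\om$ as a
concatenation of words from a set $W$ with $\#W\leq(2C)^C$.

An occurrence of $w\in W$ spans $C+1$ markers, and two of them carry the same
special word. Hence there is a legal word of length greater than $n$ with a
period at most $|w|$. By compactness and the absence of periodic points, the
least possible period of such a word tends to infinity with $n$. So the words
of $W$ are as long as we wish.
\end{proofof}

\section{Superlinear complexity}
The construction below is a variant of the one in \cite{ADZ}. The additional
point is that the exponents $N_n$ can be chosen after the number of words has
been fixed.

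\medskip

\begin{proofof}{Theorem~\ref{thmSharp}}
For a word $w$ let $\sigma(w)=\{E:|\tr A_w|\leq2\}$. Let $W_0$ consist of two
distinct letters. Given $W_n$, put $d_n=\#W_n$ and
$\Sigma_n=\bigcup_{w\in W_n}\sigma(w)$. Let $u_n$ be the concatenation, in any
order, of the words $w^3$ with $w\in W_n$. Define
\[
W_{n+1}=\{u_nw^{N_n+k}:w\in W_n,\ 0\leq k<K_n\},
\]
where we choose first $K_n\geq2$ and then $N_n$. Let $\Om$ be the set of
sequences all of whose finite subwords occur in words of $\bigcup W_n$. Every
$\om\in\Om$ is a concatenation of words from $W_{n+1}$, and each of these
contains $w^3$ for all $w\in W_n$. So $\Om$ is minimal and these cubes are
legal.

\medskip

{\bf Choice of $K_n$.} Let $w\in W_n$. For all but countably many
$E\in\sigma(w)$ we have $\tr A_w=2\cos\theta$ with $\theta/\pi$ irrational. For
such $E$ there are real $R,\xi$ with
\[
\tr A_{u_nw^k}=\tr(A_w^kA_{u_n})=R\cos(k\theta+\xi)\qquad(k\geq0).
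\]
Since the rotation by $\theta$ is minimal, the integers $k$ with
$E\in\sigma(u_nw^k)$ have bounded gaps. So we can choose $K_n$ such that
$\Leb(\Sigma_n\setminus\Sigma_{n+1})\leq2^{-n}$, whatever the value of $N_n$.
As $\Leb(\Sigma_0)\geq4$, we get $\Leb(\bigcap\Sigma_n)\geq2$.

\medskip

{\bf The spectrum.} Let $w\in W_n$, $\ell=|w|\geq2$ and $E\in\sigma(w)$. For
the periodic potential $\dots www\dots$ there is a non-zero solution $\psi$ at
energy $E$ with $|\psi(i+\ell)|=|\psi(i)|$. Take $\om\in\Om$ with
$\om_1\dots\om_{3\ell}=w^3$. Let $\chi$ be equal to $1$ on $[\ell,2\ell+1]$,
equal to $0$ outside $[0,3\ell+1]$, and linear in between. Then
\[
((H_\om-E)\chi\psi)(i)=\sum_{\pm}(\chi(i\pm1)-\chi(i))\psi(i\pm1),
\]
so $\|(H_\om-E)\chi\psi\|\leq4\|\chi\psi\|/\ell$. Thus
$\dist(E,\Sigma)\leq4/\ell$. Since $\Sigma$ is closed, it contains
$\bigcap\Sigma_n$, and $\Leb(\Sigma)\geq2$.

\medskip

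{\bf Choice of $N_n$.} Write $\om\in\Om$ as a concatenation of words from
$W_{n+1}$. A subword of length $\ell\leq N_n$ meets at most one of the prefixes
$u_n$. If it meets one, it is determined by its position relative to this
prefix and by the two words of $W_n$ repeated on either side. If not, it lies
in a power of a word of $W_n$. Therefore
\begin{equation}\label{count}
p(\ell)\leq d_n^2(\ell+2|u_n|)\qquad(\ell\leq N_n).
\end{equation}
We have $d_{n+1}\leq K_nd_n$ and $|u_{n+1}|\leq C_nN_n$, where $C_n$ depends
only on $W_n$ and $K_n$. So \eqref{count} at level $n+1$ gives
\[
p(\ell)\leq(K_nd_n)^2(1+2C_n)\,\ell\qquad(N_n<\ell\leq N_{n+1}).
\]
Choose $N_n$, larger than its predecessor, so that
$\varphi(\ell)\geq(K_nd_n)^2(1+2C_n)$ for all $\ell>N_n$. Then
$p(\ell)\leq\ell\varphi(\ell)$ for all $\ell>N_0$.

\medskip

{\bf No periodic points.} Otherwise $\Om$ is a single orbit, of least period
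$P$ say. For large $n$ all words of $W_n$ begin with the same $P$ letters.
Their squares are legal, so their lengths are multiples of $P$, and they are
all powers of one word $z$. But if $u_{n-1}w^{N_{n-1}}$ and
$u_{n-1}w^{N_{n-1}+1}$ are powers of $z$, then so is $w$. Hence all words of
$W_{n-1}$ are powers of $z$ as well. Descending to $W_0$, we reach a
contradiction.
\end{proofof}

\end{document}
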